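\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BG}{\mathbb{G}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\FF}{\mathfrak{F}}
\newcommand{\Fp}{\mathfrak{p}}
\newcommand{\Chow}{\mathrm{CH}}
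\newcommand{\td}{\mathrm{td}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\ot}{\otimes}
\newcommand{\ctr}{\mathbin{\lrcorner}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}
\title[Multiplicative motivic decomposition in OG10 type]{A multiplicative motivic decomposition for Lagrangian fibrations of OG10 type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the relative Chow motive of every projective Lagrangian fibration of OG10 type is a graded algebra. It has a decomposition which lifts the decomposition theorem, is compatible with the cup-product modulo rational equivalence, and satisfies hard Lefschetz.

The geometric input is that, away from a very small set, the graph of the group law of a Lagrangian compactified Prym fibration closes up to an immersed Lagrangian.
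\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}
Let $A\to B$ be an abelian scheme of relative dimension $n$. Building on work of Beauville \cite{Bea86}, Deninger--Murre \cite{DM91} split its relative Chow motive into pieces $h_0,\dots,h_{2n}$ for which the cup-product is graded, and K\"unnemann \cite{Kun93} added a motivic hard Lefschetz theorem. The grading is multiplicative because it comes from multiplication by $N$. This map stops being a morphism when the fibers degenerate.

What survives in the presence of singular fibers is a filtration. Using Arinkin's Poincar\'e sheaf \cite{Ari13}, Maulik--Shen--Yin \cite{MSY25} constructed a multiplicative motivic perverse filtration for compactified Jacobians. Yu \cite{Yu26} constructed a Poincar\'e sheaf for compactified Pryms of \'etale double covers, and deduced the same result for the OG10 fibrations of Laza--Sacc\`a--Voisin (LSV) \cite{LSV17}. See \cite{BFIM26} for toroidal degenerations.

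The filtration need not have a multiplicative splitting: Bae--Maulik--Shen--Yin \cite{BMSY24} found counterexamples among families of nodal curves. They expected Lagrangian fibrations to behave better, formulated motivic conjectures for Beauville--Mukai systems, and verified them for elliptic K3 surfaces. Very recently, Maulik--Shen--Yin \cite{MSY26} conjectured that $R\pi_*\BQ$ has a multiplicative decomposition for every Lagrangian fibration $\pi$, and proved this for Lagrangian compactified Jacobians. Their proof rests on deformation quantization and the algebraic index theorem, and it produces identities in cohomology.

In this paper we construct the multiplicative splitting \emph{modulo rational equivalence, for all projective Lagrangian fibrations of OG10 type}.

\subsection{Main results}
We work over $\BC$, and Chow groups have rational coefficients. We write $h(X)$ for the relative Chow motive of $X\to B$ in the sense of Corti--Hanamura \cite{CH00}.

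\begin{thm}[Theorem~\ref{thm: OG10}]\label{thm A}
Let $X$ be a projective hyper-K\"ahler variety of OG10 type, and let $\pi\colon X\to\BP^5$ be a Lagrangian fibration. There is a decomposition $h(X)=\bigoplus_{k=0}^{10}h_k$ of Chow motives over $\BP^5$ with the following properties:
\begin{enumerate}
\item $h_k$ realizes to ${}^p\CH^{k+5}(R\pi_*\BQ)[-k-5]$;
\item the cup-product $h_a\ot h_b\to h_c$ vanishes unless $c=a+b$;
\item there is a $\pi$-ample class $\theta\in\Chow^1(h_2)$ such that $\theta^k\colon h_{5-k}\to h_{5+k}(k)$ is an isomorphism for $0\le k\le5$.
\end{enumerate}
\end{thm}

Nothing is assumed about sections or singular fibers. Thus the theorem covers the LSV fibrations and their projective twists, as well as fibrations with reducible or nonreduced fibers, such as those on O'Grady's resolutions. For an LSV fibration the projectors are explicit: $h_k$ is the image of $\FF_k^{-1}\circ\FF_{10-k}$, where $\FF$ is the Mukai vector of Yu's Poincar\'e sheaf.

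The method applies to other Prym fibrations. We call a family of curves \emph{versal} if it induces a simultaneous versal deformation of the singularities of each of its fibers.

\begin{thm}[Theorem~\ref{thm: main}]\label{thm B}
Let $\wt\CC\to\CC\to B$ be an \'etale double cover of families of integral projective curves with planar singularities, where $B$ is nonsingular and quasi-projective and $\CC\to B$ is versal. Suppose that the compactified Prym $\ol P\to B$ is a Lagrangian fibration of relative dimension $n$. If $n\le5$, or if all singular points of the curves have multiplicity two, then $h(\ol P)$ has a decomposition as in Theorem~\ref{thm A}, with $5$ replaced by $n$.
\end{thm}

Both results rest on the following statement. Let $\Lambda\subset\ol P\times_B\ol P\times_B\ol P$ be the closure of the locus $y_1+y_2+y_3=0$ in the smooth fibers.

\begin{thm}[Theorem~\ref{thm: immersion}]\label{thm C}
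Let $\ol P\to B$ be a Lagrangian compactified Prym fibration of a versal family of curves with simple singularities. The normalization of $\Lambda$ is nonsingular, and is immersed in $\ol P\times\ol P\times\ol P$ as a Lagrangian, over every triple in which at least one sheaf is locally generated by two elements.
\end{thm}

\subsection{Applications}
Taking Chow groups and realizations in Theorem~\ref{thm A} gives the following.

\begin{cor}\label{cor D}
Let $\pi\colon X\to\BP^5$ be as in Theorem~\ref{thm A}.
\begin{enumerate}
\item For every open $U\subset\BP^5$, the Chow ring of $\pi^{-1}(U)$ is bigraded by codimension and by the index $k$, compatibly with restriction.
\item The complex $R\pi_*\BQ$ has a multiplicative decomposition whose projectors are algebraic cycles. In particular, \cite[Conjecture~0.2]{MSY26} holds for $\pi$.
\end{enumerate}
\end{cor}

\subsection{Outline of the paper}
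We take from \cite{MSY26} the principle that multiplicativity follows when the Mukai vector of the convolution kernel is homogeneous. The symmetric normalization of the Fourier transform, and the use of an $\mathfrak{sl}_2$-triple over singular fibers, come from \cite{BMSY24}.

Section~\ref{sec: prelim} collects what we need from \cite{Yu26}. In Section~\ref{sec: graph} we prove Theorem~\ref{thm C}, by resolving $\Lambda$ with Hecke modifications and observing that a Lagrangian map cannot ramify only in codimension three. In Section~\ref{sec: Fourier} we deduce from Riemann--Roch that the Mukai vector is homogeneous up to a cycle with very small support. In Section~\ref{sec: mult} we show that this cycle can only contribute terms to the cup-product which lower the weight by more than $n$, and that hard Lefschetz forbids such terms. Section~\ref{sec: OG10} passes from LSV fibrations to Theorem~\ref{thm A}.

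\begin{rmk}
For LSV fibrations we do not prove that the small cycle itself vanishes. Accordingly, we do not claim that the decomposition is stable under the whole Fourier transform, as in the Beauville decompositions of \cite{BMSY24}. Our method does not settle the question for arbitrary Lagrangian fibrations.
\end{rmk}

\section{Preliminaries}\label{sec: prelim}

\subsection{Relative correspondences}
Let $B$ be a nonsingular quasi-projective variety of dimension $n$. Let $X$ and $Y$ be nonsingular varieties of dimension $2n$, projective over $B$. A \emph{correspondence of degree $d$} from $X$ to $Y$ is a class in $\Chow_{2n-d}(X\times_BY)$. See \cite[Section~2.2]{MSY25} for their formalism. We write ${}^t\Gamma$ for the transpose.

Put $X_B^3=X\times_BX\times_BX$. Three correspondences define a map
\[\Gamma_1\ot\Gamma_2\ot\Gamma_3\colon\Chow_*(X_B^3)\to\Chow_*(Y_B^3).\]
On all these groups, let $\psi_N$ multiply classes of dimension $2n-d$ by $N^d$. It is compatible with composition and with this action.

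For $\alpha\in\Chow^*(Y)$ and $z\in\Chow_*(Y_B^3)$, put $\alpha\ctr z=p_{23*}(p_1^*\alpha\cap z)$. This is the action of $\alpha$, viewed as a correspondence from $Y$ to $B$, on the first factor. Hence for $w\in\Chow_*(X_B^3)$,
\begin{equation}\label{eq: contraction}
\alpha\ctr(\Gamma_1\ot\Gamma_2\ot\Gamma_3)w=(\Gamma_2\ot\Gamma_3)\big({}^t\Gamma_1(\alpha)\ctr w\big).
\end{equation}

Let $\mu\in\Chow_{2n}(X_B^3)$ be the class of the small diagonal. It defines the cup-product.

\begin{defn}\label{def: MLD}
A \emph{multiplicative Lefschetz decomposition} of $\pi\colon X\to B$ consists of orthogonal projectors $\Fp_0,\dots,\Fp_{2n}$ of degree zero, with sum $\Delta_X$ and images $h_k$, and of a $\pi$-ample class $\theta\in\Chow^1(X)$, such that:
\begin{enumerate}
\item ${}^t\Fp_k=\Fp_{2n-k}$;
\item $\mu_{abc}:=(\Fp_a\ot\Fp_b\ot\Fp_c)\mu$ vanishes unless $a+b+c=4n$;
\item $\Fp_2\theta=\theta$, and $\theta^k\colon h_{n-k}\to h_{n+k}(k)$ is an isomorphism for $0\le k\le n$.
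\end{enumerate}
\end{defn}

By (1), the cup-product $h_a\ot h_b\to h_c$ is the class $\mu_{2n-a,2n-b,c}$. So (2) says that it vanishes for $c\ne a+b$.

\begin{lem}\label{lem: realization}
In a multiplicative Lefschetz decomposition, the realization of $h_k$ is ${}^p\CH^{k+n}(R\pi_*\BQ)[-k-n]$.
\end{lem}
\begin{proof}
Let $M^{i,k}$ be the $(2n+i)$-th perverse cohomology sheaf of the realization of $h_{n+k}$. Then $\theta$ maps $M^{i,k}$ to $M^{i+2,k+2}$. For fixed $d$, the graded object $\bigoplus_kM^{k+d,k}$ satisfies hard Lefschetz with center $k=0$ by (3). It also satisfies it with center $k=-d$, by the relative hard Lefschetz theorem. Since it is bounded, it vanishes for $d\ne0$.
\end{proof}

For a perfect complex $E$ on a nonsingular variety $M$, supported on a closed subset $Z$, the \emph{Mukai vector} is
\[v(E)=\sqrt{\td_M}\cap\big(\ch_Z^M(E)\cap[M]\big)\in\Chow_*(Z).\]
By Riemann--Roch \cite[Chapter~18]{Ful98} and the multiplicativity of localized Chern characters, $v$ takes composition of kernels to composition of correspondences. Similarly, it respects the action of kernels on complexes supported on $X_B^3$.

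\subsection{Fibrations of Prym type}\label{subsec: setup}

\begin{defn}
A projective Lagrangian fibration $Y\to B$ with a section is \emph{of Prym type} if there are a smooth surjection $T\to B$ and an \'etale double cover $\wt\CC\to\CC$ of families of integral projective curves over $T$ such that:
\begin{enumerate}
\item $\CC\to T$ is versal, and its fibers have simple planar singularities;
\item $Y\times_BT$, with its section, is the compactified Prym $\ol P$ of $\wt\CC\to\CC$;
\item the normalized Poincar\'e sheaf of $\ol P$ descends to a sheaf $\CP$ on $Y\times_BY$.
\end{enumerate}
\end{defn}

\begin{exmp}\label{ex: LSV}
The LSV fibration of a general cubic fourfold is of Prym type, with $n=5$ and with $T$ the space of very good lines in hyperplane sections. For (1), see \cite[Section~3]{LSV17}, especially Proposition~3.6 and Corollary~3.9. Condition (2) is the construction of \cite{LSV17}, and (3) is \cite[Proposition~6.4]{Yu26}.

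The fibrations of Theorem~\ref{thm B} are of Prym type with $T=B$. Indeed, double points are simple. If $n\le5$, versality bounds the Tjurina numbers by $5$, which again forces simple singularities.
\end{exmp}

Let $Y\to B$ be of Prym type, with symplectic form $\sigma$. Subtracting from $\sigma$ the pullback of its restriction to the section does not change $\sigma^n$, so we may assume that the section is Lagrangian. The generalized Prym descends to a group scheme $P\subset Y$ acting on $Y$. The fibers $Y_b$ are integral local complete intersections, and $Y\setminus P$ has codimension at least two. Let $\delta(b)$ be the dimension of the affine part of $P_b$, and let $y\mapsto-y$ be the involution given by dualizing sheaves. We use the following results of \cite{Yu26}.

\begin{enumerate}
\item[(P1)] The sheaf $\CP$ is flat over both factors. Its fibers $\CP_y$ are maximal Cohen--Macaulay, are invertible on $P_b$, and satisfy $\CP_y^\vee\cong\CP_{-y}$. \'Etale locally on $B$, it is symmetric and satisfies the theorem of the square for the action of $P$ (Theorem~0.1, Lemmas~3.6 and~3.7).
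\item[(P2)] The kernel $\CP$ is invertible, with inverse $\CP^{-1}=\CP^\vee\ot\omega_{Y/B}[n]$ (Proposition~4.2, Theorems~4.3 and~6.5).
\item[(P3)] The locus $\{\delta\ge d\}\subset B$ has codimension at least $d$, and $Y\to B$ has full support (Lemma~2.1, Proposition~6.2).
\item[(P4)] Two sheaves in $\ol P_t$ lie in the same $P_t$-orbit if and only if they are isomorphic at every point of $\wt\CC_t$ (Proposition~2.8).
\end{enumerate}
A simple curve singularity has finitely many torsion-free modules of rank one \cite{GK85}. So (P4) shows that $P_b$ has finitely many orbits on $Y_b$.

\smallskip
\noindent\textbf{Standing assumption.} \emph{Until the end of Section~\ref{sec: mult}, either $X=Y$, or $Y$ is an LSV fibration and $\pi\colon X\to B$ is an \'etale Shafarevich--Tate twist of it.}
\smallskip

In the second case $X$ is a projective hyper-K\"ahler variety, and the twist has finite order $m$. By \cite[Theorem~6.7]{Yu26} and its proof, there are a $\boldsymbol\mu_m$-gerbe $\mathscr Y\to Y$ and an invertible kernel of weight one on $X\times_B\mathscr Y$, with inverse as in (P2). \'Etale locally on $B$ we have $X\cong Y$, and the kernel is $\CP$ tensored with an $m$-torsion line bundle on $\mathscr Y$. We denote this kernel again by $\CP$.

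As in \cite[Section~4.4]{MSY25}, we identify the Chow groups of gerbes with those of their coarse spaces by pullback. The formalism of Mukai vectors then applies, provided that only complexes of weight zero are pushed forward along $\mathscr Y$. We suppress the gerbe from the notation, and put $m=1$ when $X=Y$.

\subsection{A dimension bound}
We need Arinkin's bound with the cotangent sheaf inserted. The sheaf $\Omega_{Y/B}$ has a two-term locally free resolution, and its derived restriction to $Y_b$ is $\Omega_{Y_b}$. All tensor products below are derived.

\begin{lem}\label{lem: bound}
Let $j\colon Y_b\to Y$ be the inclusion of a fiber. Fix $y_2,\dots,y_r\in Y_b$ and $l\ge0$. For the untwisted Poincar\'e sheaf, the closed set $A$ of points $y_1\in Y_b$ such that
\[R\Gamma\big(Y,\ j_*\CP_{y_1}\ot\dots\ot j_*\CP_{y_r}\ot\Omega_{Y/B}^{\ot l}\big)\ne0\]
has dimension at most $\delta(b)$.
\end{lem}
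\begin{proof}
We follow \cite[Proposition~7.2]{Ari13} and \cite[Proposition~4.5]{Yu26}. The cohomology sheaves of $Lj^*j_*\CP_y$ are sums of copies of $\CP_y$. So for $y_1\in A$, some hypercohomology group of $\CP_{y_1}\ot\dots\ot\CP_{y_r}\ot\Omega_{Y_b}^{\ot l}$ on $Y_b$ is nonzero.

The line bundle $\bigotimes_i\CP_{y_i}|_{P_b}$ defines a commutative extension of $P_b$ by $\BG_m$. By the theorem of the square and the $P_b$-equivariance of $\Omega_{Y_b}$, the extension acts on this finite-dimensional group, with $\BG_m$ acting with weight one. A common eigenvector splits the extension. Hence the isomorphism class of $\CP_{y_1}|_{P_b}$ is constant along $A$.

By Step~2 of the proof of \cite[Proposition~4.5]{Yu26}, the $g\in P_b$ for which $\CP_g|_{P_b}$ has a given class lie in countably many subvarieties of dimension $\delta(b)$. So the fibers of the action map $P_b\times A\to Y_b$ have dimension at most $\delta(b)$, and $\dim A\le\delta(b)$.
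\end{proof}

\section{The graph of the group law}\label{sec: graph}
Let $\Lambda\subset Y_B^3$ be the closure of the locus $y_1+y_2+y_3=0$ in the smooth fibers. It has dimension $3n$ and is symmetric in the three factors. It is Lagrangian in $Y^3$ for the sum of the three copies of $\sigma$. Indeed, over the smooth locus $U\subset B$ the Hamiltonian flows identify $Y_U$ with a quotient of $T^*U$, and $\Lambda$ with the image of the conormal bundle of the small diagonal of $U^3$. Let $\nu\colon\wt\Lambda\to Y^3$ be its normalization.

Call a point of $Y$ \emph{good} if it is the image of a sheaf $F\in\ol P$ all of whose stalks are generated by two elements. The good points form an open set. Let $W\subset Y$ be its complement.

\begin{thm}\label{thm: immersion}
We have $\dim W\le2n-7$, and $W$ is empty if all singular points of the curves have multiplicity two. Over the complement of $W_B^3=W\times_BW\times_BW$, the variety $\wt\Lambda$ is nonsingular and $\nu$ is unramified.
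\end{thm}

We first reduce the problem to codimension two.

\begin{lem}\label{lem: purity}
Let $(M,\sigma)$ be a nonsingular symplectic variety of dimension $2d$. Let $\rho\colon H\to M$ be a morphism from a nonsingular variety of dimension $d$ with $\rho^*\sigma=0$. If $\rho$ is unramified outside a closed subset of codimension at least three, then $\rho$ is unramified.
\end{lem}
\begin{proof}
The differential of $\rho$ and its transpose form a complex
\[0\to T_H\to\rho^*T_M\cong\rho^*\Omega_M\to\Omega_H\to0,\]
which is exact precisely where $\rho$ is unramified. Suppose that $R$ is the local ring of a generic point of the ramification locus. Over $R$ the complex has homology of finite length. Since $\operatorname{depth}R\ge3$, the acyclicity lemma \cite[Lemma~20.11]{Eis95} shows that it resolves $\Omega_{H/M}\ot R$. This is impossible, because a nonzero $R$-module of finite length has projective dimension $\dim R\ge3$.
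\end{proof}

\subsection{Local deformations}
Replacing $T$ by an \'etale cover, we assume that $\wt\CC\to T$ has a section $s$ in its smooth locus, so that universal sheaves exist. Let $\iota$ be the covering involution. Every $F\in\ol P$ is fixed by $\tau\colon F\mapsto\iota^*F^\vee$.

Fix $F\in\ol P_t$ and $p\in\wt\CC_t$. Let $\mathsf D_p$ be the groupoid of deformations of the pair $(\widehat\CO_p,\widehat F_p)$ over Artin local $\BC$-algebras. We recall its description from \cite{FGvS99}. There is a square matrix $\phi$ over $\BC[[u,v]]$ with
\[\widehat F_p=\coker\phi,\qquad\widehat\CO_p=\BC[[u,v]]/(\det\phi).\]
Every lift of $\phi$ gives a deformation by the same formulas, and every deformation arises in this way. In particular $\mathsf D_p$ is unobstructed. The dual module is presented by the transposed matrix.

\begin{lem}\label{lem: local}
Let $p_1,\dots,p_k\in\wt\CC_t$ have distinct images in $\CC_t$. Then the map from the formal neighborhood of $F$ in $\ol P$ to $\prod_i\mathsf D_{p_i}$ is smooth.
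\end{lem}
\begin{proof}
We may enlarge the set so that it contains one point over each singular point of $\CC_t$. By the proof of \cite[Proposition~2.8]{Yu26}, we can write $F=G\ot\iota^*G^\vee$, where $G$ has degree zero and is invertible away from the $p_i$.

Consider the formal neighborhood of $G$ in the relative compactified Jacobian of $\wt\CC$. Over a given deformation of the curve, there is no obstruction to gluing local deformations of $G$, since $H^2(\mathcal End\,G)=0$; see \cite{FGvS99}. Together with versality, this shows that the neighborhood is smooth over $\prod_i\mathsf D_{p_i}$.

This map factors through the morphism $G\mapsto G\ot\iota^*G^\vee$ to $\ol P$, because $\iota^*G^\vee$ is invertible at each $p_i$. So the map in the statement is surjective on tangent spaces. Its source is unobstructed, hence it is smooth.
\end{proof}

We will estimate codimensions by means of test families, using the following fact.
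\begin{enumerate}
\item[$(*)$] Let $R\to A$ be a local homomorphism of power series rings over $\BC$. If the preimage of a closed subset of $\Spec R$ has codimension at least $c$, then so does the subset.
\end{enumerate}
This holds because the graph of the map is cut out by $\dim R$ equations in $\Spec(R\widehat\ot A)$.

\begin{lem}\label{lem: W}
The first sentence of Theorem~\ref{thm: immersion} holds.
\end{lem}
\begin{proof}
Use the test family $\phi+C$, where $C$ is a matrix of indeterminates. By Lemma~\ref{lem: local}, it is induced by a map $\Spec\BC[[C]]\to\ol P$. The locus where $\phi+C$ has corank at least three is empty or has codimension $9$ in $\Spec\BC[[u,v,C]]$. It is finite over $\Spec\BC[[C]]$, so its image has codimension at least $7$.

By $(*)$, the sheaves which need three generators somewhere have codimension at least $7$ in $\ol P$. This locus contains the preimage of $W$. Finally, if $\phi$ has corank at least three at a point, then $\det\phi$ has multiplicity at least three there.
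\end{proof}

\subsection{An Abel map}
Fix an even integer $\ell$. Let $S$ be the open subset of the relative Hilbert scheme of $\wt\CC\to T$ which parameterizes curvilinear subschemes $Z$ of length $\ell$ with $Z\cap\iota Z=\emptyset$. Put
\[E_Z=I_Z\ot\iota^*I_Z^\vee.\]
This sheaf lies in $\ol P$. Indeed, it is $G\ot\iota^*G^\vee\ot\CO(\ell(\iota s-s))$ with $G=I_Z(\ell s)$, and the last factor lies in the Prym because $\ell$ is even. Define
\[V=P\times_BS,\qquad a\colon V\to\ol P,\quad(L,Z)\mapsto L\ot E_Z.\]

\begin{lem}\label{lem: Abel}
The morphism $a$ is smooth. Every $F\in\ol P$ whose stalks are generated by two elements lies in its image, for a suitable $\ell$.
\end{lem}
\begin{proof}
Let $A\to A'$ be a small extension, and let $F_A\in\ol P(A)$ restrict to $L'\ot E_{Z'}$. Let $F$ be its closed fiber. At each point $p$ of $Z'$, a trivialization of $L'$ embeds the completed stalk of $F_{A'}$ into the structure sheaf, with image $I_{Z'}$. The curve is Gorenstein, so $\Ext^1(\widehat F_p,\widehat\CO_p)=0$ and the embedding lifts to $A$. The cokernels of these lifts define a flat lift $Z$ of $Z'$.

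Choose any lift $L$ of $L'$. Then $F_A$ and $L\ot E_Z$ differ by a $\tau$-invariant class in $\Ext^1(F,F)$. This class is locally trivial along $Z$ by construction, along $\iota Z$ by invariance, and elsewhere because $F$ is invertible there. So it lies in $H^1(\mathcal End\,F)^\tau$, which is a quotient of $H^1(\CO)^\tau=\operatorname{Lie}P_t$. We can therefore remove it by changing $L$. This proves smoothness.

Now let $F$ be as in the statement. In each pair of conjugate points where $F$ is not invertible, choose one point $p$. There $\phi$ is a $2\times2$ matrix with entries in the maximal ideal. Simple singularities have multiplicity at most three, so some entry has order one. After a general change of basis, the first column $(\phi_{11},\phi_{21})$ contains an entry of order one and does not vanish identically on any branch. Then
\[Z_p=\{\phi_{11}=\phi_{21}=0\}\]
is a finite curvilinear subscheme of the curve. The row $(-\phi_{21},\phi_{11})$ of the adjugate matrix maps $\widehat F_p$ onto the ideal of $Z_p$. This is an isomorphism, as both modules are torsion-free of rank one.

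Let $Z$ be the union of the $Z_p$, with one smooth point added if needed to make the length even. Then $E_Z$ and $F$ are isomorphic at every point, and (P4) concludes the proof.
\end{proof}

\subsection{Hecke modifications}
Let $\CH\to V\times_T\ol P$ be the projective morphism which parameterizes, over $(L,Z,F)$, the quotients $F|_Z\twoheadrightarrow Q$ of $\CO_Z$-modules such that
\begin{enumerate}
\item $Q$ is locally free of rank $\ell$ over the base;
\item every section of $\CO_Z$ has the same characteristic polynomial on $Q$ as on $\CO_Z$.
\end{enumerate}
If $\CO_Z$ is generated as an algebra by one element, it is enough to impose (2) on that element. Put $F'=\ker(F\to Q)$. Where $F$ is invertible along $Z$ we must have $Q=F|_Z$, so $\CH\to V\times_T\ol P$ is an isomorphism over that locus.

\begin{prop}\label{prop: Hecke}
The scheme $\CH$ is nonsingular. The locus where $F$ is not invertible along $Z$ has codimension at least two. The locus $\Sigma$ where neither $F$ nor $F'$ is invertible along $Z$ has codimension at least three.
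\end{prop}
\begin{proof}
Fix a point of $\CH$. For $p\in Z$, let $\mathsf E_p$ be the groupoid of deformations of $(\widehat\CO_p,\widehat F_p,Z_p,\widehat F_p\to Q_p)$ subject to (1) and (2). The formal neighborhood of our point is smooth over the fiber product of $\ol P$ and $\prod\mathsf E_p$ over $\prod\mathsf D_p$, the extra parameter being $L$. By Lemma~\ref{lem: local}, it is smooth over $\prod\mathsf E_p$.

\medskip
\noindent{\bf Step 1.} We show that $\mathsf E_p$ is unobstructed. Choose coordinates in which $Z_p$ is given by $v=u^e=0$, and let $r$ be the size of $\phi$. A deformation over $A$ is described by the following data:
\begin{itemize}
\item an $e\times e$ matrix $\alpha$ and a polynomial $g$ of degree less than $e$; here $Q=A^e$, with $u$ and $v$ acting by $\alpha$ and $g(\alpha)$, and the ideal of $Z$ in the plane is $I=(v-g(u),\det(u-\alpha))$;
\item a surjection $\epsilon\colon A[[u,v]]^r\to Q$, that is, $r$ vectors in $A^e$;
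\item an $r\times r$ matrix $\phi$ whose columns lie in $K=\ker\epsilon$.
\end{itemize}
Conversely, all such data lifting the given ones define a deformation. The only thing to check is that $Z$ lies on the curve $\det\phi=0$. As $Q$ is a quotient of $\coker\phi$, its zeroth Fitting ideal contains $\det\phi$. Modulo $v-g(u)$ this Fitting ideal is generated by $\det(u-\alpha)$. So it is contained in $I$.

To lift along a small extension, lift $\alpha$, $g$ and $\epsilon$ arbitrarily. Since $Q$ is flat, $K$ commutes with base change, and so the columns of $\phi$ lift. Thus $\CH$ is nonsingular.

\medskip
\noindent{\bf Step 2.} We construct a test family. Let $A_0$ be the power series ring over which the coefficients of $(\alpha,g,\epsilon)$ vary freely, for all points of $Z$ at once. By Step~1, each $\phi$ lifts to $A_0$. Choose elements of $K$ which generate the finite $A_0$-module $K/IK$. Add to each column of $\phi$ a combination of them with indeterminate coefficients $c$.

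The resulting formal deformation is induced by a map $\Spec A_0[[c]]\to\CH$. By $(*)$, we may estimate the codimensions there. The modules
\[F|_Z=\coker(\CO_Z^r\to\CO_Z^r),\qquad F'|_Z=\coker(\CO_Z^r\to K/IK)\]
are defined over $A_0[c]$, and the sheaves are invertible along $Z$ exactly when these modules are locally cyclic. So we may compute on $\Spec A_0[c]$.

Matrices without a cyclic vector have codimension three. We may therefore fix a geometric point of $\Spec A_0$ at which $Q\cong\CO_Z$. Let $q$ be a point of $Z$ over it. Since $Z$ is a complete intersection in the plane, the fiber $K(q)$ has dimension $r+1$, and its image $K_0(q)$ in the fiber of $\CO^r$ has dimension $r-1$. As $c$ varies, the maps
\[\phi_q\colon\kappa(q)^r\to K(q)\]
at the different points $q$ are arbitrary and independent. More precisely, their collection is a surjective affine-linear function of $c$.

The sheaf $F$ fails to be invertible at $q$ when $\phi_q$ does not surject onto $K_0(q)$. The sheaf $F'$ fails to be invertible at $q$ when $\phi_q$ is not injective. For $r=1$ the first condition is empty. For $r\ge2$ they are two distinct irreducible conditions of codimension two. Imposing both has codimension at least three at the same point, and codimension four at two different points.
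\end{proof}

\subsection{Proof of Theorem~\ref{thm: immersion}}
By Lemma~\ref{lem: W} and symmetry, it remains to treat the points of $\wt\Lambda$ whose first coordinate $y$ is good. Choose $\ell$ so that $y$ is in the image of the smooth map $\ol a\colon V\to\ol P\to Y$.

\medskip
\noindent{\bf Step 1.} We map $\CH$ to $\Lambda$. The inclusion $F'\subset F$ gives $F\cong\iota^*F^\vee\subset\iota^*F'^\vee$. Glue $F'$ on the complement of $\iota Z$ to $\iota^*F'^\vee$ on the complement of $Z$. The result is a flat family $F''$ of torsion-free sheaves of rank one and degree zero. It is defined locally on $\CH$, uniquely up to isomorphism. Over smooth curves, $F''=F\ot E_Z$.

By Proposition~\ref{prop: Hecke}, a dense open subset of $\CH$ is open in $V\times_T\ol P$, which is flat over $T$. So the points over smooth curves are dense in $\CH$. It follows that $F''\in\ol P$, and we obtain a proper morphism
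\[\rho\colon\CH\to V\times_BY\times_BY,\qquad(L,Z,F,Q)\mapsto\big((L,Z),\,F,\,(L\ot F'')^\vee\big).\]
It is birational onto $V\times_Y\Lambda$.

\medskip
\noindent{\bf Step 2.} We show that $\rho$ is unramified outside $\Sigma$. This is clear where $F$ is invertible along $Z$. Suppose that $F'$ is invertible along $Z$. Since $I_Z$ kills $Q$, there is a natural map
\[F\to\mathcal Hom(I_Z,F')=F'\ot I_Z^\vee.\]
On a fiber both sides contain $F'$ with colength $\ell$, by Gorenstein duality. So the map is an isomorphism, and by flatness it is one in families. With its dual along $\iota Z$, it gives an isomorphism $F\cong F''\ot E_Z^\vee$ which is the identity away from $Z\cup\iota Z$.

Consider a first-order deformation in which the curve, $L$, $Z$, $F$ and $F''$ are constant. The sheaf $F$ is simple, so this isomorphism is constant up to a unit of the base. Away from $\iota Z$, the subsheaf $F'\subset F$ is the image of $F''$ under it. Hence $F'$ is constant as a subsheaf, and the deformation is trivial.

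\medskip
\noindent{\bf Step 3.} We pass to a slice. Shrink $V$ around a point over $y$, and choose $V\to\BA^d$ so that $V\to Y\times\BA^d$ is \'etale. Let $V_c$ and $\CH_c$ be the fibers over a general point $c\in\BA^d$. Then $V_c\to Y$ is \'etale, and its image contains $y$. By generic smoothness, $\CH_c$ is nonsingular of dimension $3n$. Moreover $\Sigma\cap\CH_c$ has codimension at least three, and $\CH_c\to V_c\times_Y\Lambda$ is proper and birational.

Lemma~\ref{lem: purity} now shows that $\CH_c\to V_c\times Y\times Y$ is unramified, hence finite. So $\CH_c$ is the normalization of $V_c\times_Y\Lambda$, which is $V_c\times_Y\wt\Lambda$. The theorem follows by \'etale descent.\qed

\section{The Fourier transform and the convolution kernel}\label{sec: Fourier}

\subsection{Projectors}
Let $i\colon X\times_BY\to X\times Y$ be the inclusion. Write
\[\FF=v(i_*\CP)=\sum_{k\ge0}\FF_k,\qquad\FF^{-1}=v(i_*\CP^{-1})=\sum_{k\ge0}\FF_k^{-1},\]
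where $\FF_k$ and $\FF_k^{-1}$ have dimension $3n-k$, that is, degree $k-n$. We regard $\FF$ as a correspondence from $X$ to $Y$, and $\FF^{-1}$ is its inverse.

The canonical bundles of $X$ and $Y$ are trivial. So $i_*\CP^{-1}\cong(i_*\CP)^\vee[2n]$, and the Todd classes have only even components. Therefore
\begin{equation}\label{eq: transpose}
\FF_k^{-1}=(-1)^{k-n}\,{}^t\FF_k.
\end{equation}

The next statement is the Fourier vanishing of \cite{MSY25,Yu26}. Our Todd classes are distributed differently from theirs, so we give the argument.

\begin{prop}\label{prop: FV}
If $j+k<2n$, then $\FF_j^{-1}\circ\FF_k=0$ and $\FF_j\circ\FF_k^{-1}=0$.
\end{prop}
\begin{proof}
Let $N\equiv1\pmod m$ be positive, and put
\[G_N=\FF^{-1}\circ\psi_N\FF=\sum_{j,k}N^{k-n}\,\FF_j^{-1}\circ\FF_k.\]
Let $\psi^N$ be the Adams operation on $K$-theory with supports. It multiplies $\ch_k$ by $N^k$, and $\psi^NE$ is a linear combination of direct summands of $E^{\ot N}$; see \cite[Section~3.5]{MSY25}. Thus
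\[\psi_N\FF=N^{-2n}\,u_X\,u_Y\cap v(\psi^Ni_*\CP),\]
where $u_X$ and $u_Y$ are polynomials in the Chern classes of $X$ and of $Y$.

Each $\ch_k(\Omega_{Y/B})$ is a linear combination of the classes $\ch(\psi^l\Omega_{Y/B})$. So $u_Y$ is a $\Chow^*(B)$-linear combination of Chern characters of summands of tensor powers of $\Omega_{Y/B}$. Hence $G_N$ is a $\Chow^*(X)$-linear combination of Mukai vectors of summands of the kernels
\[(i_*\CP^{-1})\circ\big((i_*\CP)^{\ot N}\ot\Omega_{Y/B}^{\ot l}\big).\]
The congruence on $N$ makes the weight along $Y$ zero, and cancels the torsion line bundle in the twisted case.

By Lemma~\ref{lem: bound}, the support of such a kernel meets $X_b\times X_b$ in dimension at most $n+\delta(b)$. By (P3), it has dimension at most $2n$. So $G_N$ has no component of negative degree. As this holds for infinitely many $N$, the first vanishing follows.

The second follows in the same way from $\FF\circ\psi_N\FF^{-1}$. Here one pushes forward along $X$, to which Lemma~\ref{lem: bound} applies because $X\cong Y$ \'etale locally on $B$.
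\end{proof}

\begin{cor}\label{cor: projectors}
The correspondences $\Fp_k=\FF_k^{-1}\circ\FF_{2n-k}$, for $0\le k\le2n$, are orthogonal projectors with sum $\Delta_X$, and ${}^t\Fp_k=\Fp_{2n-k}$. On the cohomology of a smooth fiber they induce the K\"unneth projectors.
\end{cor}
\begin{proof}
Their sum is the degree zero part of $\FF^{-1}\circ\FF=\Delta_X$. The degree $l-k$ part of $\FF\circ\FF^{-1}=\Delta_Y$ reads
\[\sum_{a+b=2n+l-k}\FF_a\circ\FF_b^{-1}=\delta_{kl}\,\Delta_Y.\]
Compose with $\FF_k^{-1}$ on the left and $\FF_{2n-l}$ on the right. By Proposition~\ref{prop: FV}, only terms with $a\ge2n-k$ and $b\ge l$ survive. There is just one such term, and we get $\Fp_k\circ\Fp_l=\delta_{kl}\Fp_k$.

The formula for the transpose follows from \eqref{eq: transpose}. On a smooth fiber the Todd classes are trivial, so $\FF$ restricts in cohomology to the exponential of the Poincar\'e class in $H^1\ot H^1$. This gives the last claim.
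\end{proof}

\subsection{The convolution kernel}
Let $q\colon X\times_BY_B^3\to Y_B^3$ be the projection, and put
\[\CE=p_{01}^*\CP\ot p_{02}^*\CP\ot p_{03}^*\CP,\qquad\CK=Rq_*\CE.\]
As a complex on $Y^3$, $\CK$ is the Fourier--Mukai transform, in all three variables, of the structure sheaf of the small diagonal $\Delta^{\mathrm{sm}}\colon X\to X^3$. Hence
\begin{equation}\label{eq: vK}
v(\CK)=\FF^{\ot3}\,\Delta^{\mathrm{sm}}_*\big(\td_X^{-1/2}\big)\in\Chow_*(Y_B^3).
\end{equation}

\begin{lem}\label{lem: K}
We have $\CK[n]\cong\nu_*\CL$ for a line bundle $\CL$ on $\wt\Lambda$ such that $\CL^{\ot m}$ is pulled back from $B$.
\end{lem}
In the twisted case, $\CL$ lives on the gerbe induced on $\wt\Lambda$.
\begin{proof}
Let $\Lambda^\circ\cong P\times_BY$ be the part of $\Lambda$ where $y_1\in P$. By the theorem of the square and (P2), the restriction of $\CK[n]$ to $\{y_1\in P\}$ is a line bundle $\CL^\circ$ on $\Lambda^\circ$. \'Etale locally on $B$, it is the restriction of an $m$-torsion line bundle on $Y_B^3$. The same description holds where $y_2\in P$ or $y_3\in P$.

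By Lemma~\ref{lem: bound}, the part of $\Supp\CK$ over $b$ where $y_2,y_3\notin P$ has dimension at most $2(n-1)+\delta(b)$. By (P3), these parts have total dimension at most $3n-2$. Since $Y\setminus P$ has codimension at least two, we conclude that
\[\dim(\Supp\CK\setminus\Lambda^\circ)\le3n-2.\]

The sheaf $\CE$ is flat over $X$ with maximal Cohen--Macaulay fibers, so it is maximal Cohen--Macaulay. Thus $\CK$ lies in degrees at most $n$, and by Grothendieck duality its derived dual on the Gorenstein scheme $Y_B^3$ lies in degrees at most $0$. Its support has codimension $n$. By \cite[Lemma~7.6]{Ari13}, used as in \cite[Section~4.3]{Yu26}, $\CK[n]$ is a Cohen--Macaulay sheaf of pure dimension $3n$.

Therefore $\CK[n]$ is the direct image of $\CL^\circ$. Let $\CL$ be the direct image of $\CL^\circ$ on $\wt\Lambda$. By normality, it is an $m$-torsion line bundle \'etale locally on $B$. The proper map $\wt\Lambda\to B$ has connected general fibers, so it pushes $\CO$ forward to $\CO_B$. Hence $\CL^{\ot m}$ is pulled back from $B$.
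\end{proof}

\begin{thm}\label{thm: purity}
There is $\gamma\in\Chow^1(B)$ such that $\kappa:=e^{-\gamma}\cap v(\CK)$ differs from $(-1)^n[\Lambda]$ by a class supported on $W_B^3$.
\end{thm}
\begin{proof}
Remove $W_B^3$. By Theorem~\ref{thm: immersion}, $\nu$ is now a Lagrangian immersion, so its normal bundle is $\Omega_{\wt\Lambda}$. Hence $\nu^*\td_{Y^3}=\td_{\wt\Lambda}^2\,e^{-c_1(\wt\Lambda)}$. Riemann--Roch gives
\[v(\nu_*\CL)=\nu_*\big(e^{c_1(\CL)}\,\td_{\wt\Lambda}\,\nu^*\td_{Y^3}^{-1/2}\big)=\nu_*\,e^{c_1(\CL)+c_1(\wt\Lambda)/2}.\]
The canonical bundle of $\Lambda^\circ=P\times_BY$ comes from $B$, and $\wt\Lambda\setminus\Lambda^\circ$ has codimension at least two. With Lemma~\ref{lem: K}, this shows that the exponent is the pullback of a class $\gamma\in\Chow^1(B)$. The localization sequence finishes the proof.
\end{proof}

When $W$ is empty, this is the convolution purity of \cite[Definition~0.4]{MSY26}, lifted to Chow groups.

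\section{Multiplicativity}\label{sec: mult}
Fix a $\pi$-ample class $H\in\Chow^1(X)$, and put $\theta=\Fp_2H$.

\begin{thm}\label{thm: main}
Let $X\to B$ and $Y\to B$ be as in Section~\ref{subsec: setup}. Suppose that $n\le5$ or that $W$ is empty. Then $\Fp_0,\dots,\Fp_{2n}$ and $\theta$ form a multiplicative Lefschetz decomposition of $X\to B$.
\end{thm}

Theorem~\ref{thm B} follows by Example~\ref{ex: LSV}, Theorem~\ref{thm: immersion} and Lemma~\ref{lem: realization}. We keep the hypothesis of Theorem~\ref{thm: main} throughout this section. If $W$ is nonempty, then $\dim W\le2n-7$ and $n\le5$ give
\begin{equation}\label{eq: numerics}
\dim W\le n-2,\qquad\dim W_B^3\le3(n-2)<2n.
\end{equation}

\subsection{The terms of small defect}
Let $\kappa_s$ be the component of $\kappa$ of dimension $3n-s$, and put
\[\mu^{(s)}=\sum_{a+b+c=4n-s}\mu_{abc}.\]
This is the part of the cup-product which lowers the weight by $s$. We must show that it vanishes for $s\ne0$.

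\begin{lem}\label{lem: defect}
The class $\mu^{(s)}$ is the component of dimension $2n$ of $(\FF^{-1})^{\ot3}\kappa_s$. In particular, $\mu^{(s)}=0$ for $s<0$ and for $0<s\le n$.
\end{lem}
\begin{proof}
By \eqref{eq: vK} we have $\kappa=\FF^{\ot3}\mu'$, where $\mu'$ is $\mu$ plus classes of dimension less than $2n$. Apply $\psi_N$ and then $(\FF^{-1})^{\ot3}$. This gives
\[\sum_sN^{s-n}\,(\FF^{-1})^{\ot3}\kappa_s=G_N^{\ot3}\,\psi_N\mu'.\]
By Proposition~\ref{prop: FV}, $G_N$ is $\sum_kN^{n-k}\Fp_k$ plus terms of positive degree. So the component of dimension $2n$ of the right-hand side is $\sum N^{3n-a-b-c}\mu_{abc}$. Comparing powers of $N$ proves the first claim.

For $s\ne0$ the class $\kappa_s$ is supported on $W_B^3$, by Theorem~\ref{thm: purity}. If also $s\le n$, it has dimension at least $2n$, so it vanishes by \eqref{eq: numerics}.
\end{proof}

\subsection{The Lefschetz operator}
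Let $e=\Delta_*\theta$ be the correspondence given by multiplication by $\theta$.

\begin{lem}\label{lem: theta}
The class $\theta$ is $\pi$-ample, and $e\circ\Fp_k=\Fp_{k+2}\circ e$ for all $k$.
\end{lem}
\begin{proof}
By Corollary~\ref{cor: projectors}, $\theta-H$ is numerically trivial on the smooth fibers. For a flat projective family with integral fibers, $\mathrm{Pic}^\tau$ is closed in the Picard scheme \cite[Theorem~9.6.16]{Kle05}. So $\theta-H$ is numerically trivial on all fibers, and $\theta$ is $\pi$-ample.

We have $\theta\ctr\mu=e$, and ${}^t\Fp_a(\theta)=0$ unless $a=2n-2$. By \eqref{eq: contraction},
\[\theta\ctr\mu^{(s)}=\sum_{b+c=2n+2-s}(\Fp_b\ot\Fp_c)e=\sum_k\Fp_{k+2-s}\circ e\circ\Fp_k.\]
It suffices to show that this vanishes for $s\ne0$. By Lemma~\ref{lem: defect}, \eqref{eq: contraction} and \eqref{eq: transpose}, it is enough to prove that $\FF_j(\theta)\ctr\kappa_s=0$ for all $j$.

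The class $\theta$ lies in the image of $\FF_2^{-1}$. So $\FF_j(\theta)=0$ for $j<2n-2$, by Proposition~\ref{prop: FV}. For the other $j$, the class $\FF_j(\theta)$ has codimension
\[1+j-n\ge n-1>\dim W.\]
Such a class acts as zero on every subvariety of $W_B^3$. Indeed, after a proper birational modification of the subvariety, its first projection factors through a nonsingular variety of dimension at most $\dim W$. Since $\kappa_s$ is supported on $W_B^3$, we are done.
\end{proof}

\begin{lem}\label{lem: HL}
The morphisms $\theta^k\colon h_{n-k}\to h_{n+k}(k)$ are isomorphisms.
\end{lem}
\begin{proof}
By \cite{Jin16}, relative Chow motives embed fully faithfully into the triangulated category of constructible motives over $B$. Let $C$ be the cone of $\theta^k$ there. We use the Betti realization of \cite{Ayo10}, which commutes with the six operations.

The realizations of $h_{n\pm k}$ are summands of $R\pi_*\BQ$. By (P3), they are sums of shifted intersection complexes with full support. The realization of $\theta^k$ is an isomorphism over the smooth locus, by Corollary~\ref{cor: projectors} and the hard Lefschetz theorem. So it induces isomorphisms on all perverse cohomology sheaves, and $C$ has zero realization.

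For $b\in B(\BC)$, the fiber $X_b\cong Y_b$ is a finite union of $P_b$-orbits. Each orbit is isomorphic to a connected commutative algebraic group, hence to a tower of $\BG_a$- and $\BG_m$-torsors over an abelian variety. So the stalk $C_b$ lies in the thick subcategory generated by Tate twists of motives of abelian varieties. The realization is conservative on this subcategory \cite[Section~1]{Wil15}. Thus $C_b=0$ for all $b\in B(\BC)$.

Finally, $B$ and $C$ descend to a countable algebraically closed subfield of $\BC$. Every scheme-theoretic point of this model of $B$ is the image of a complex point. Field extensions are conservative for rational motives, and a constructible motive which vanishes at every point is zero. Hence $C=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm: main}}
Only condition (2) of Definition~\ref{def: MLD} remains. By Lemma~\ref{lem: HL}, the map $\theta^{k+1}\colon h_{n-k}\to h_{n+k+2}(k+1)$ is split surjective. Its kernels give a primitive decomposition of $h(X)$, as in \cite{Kun93}. The usual formulas then define a correspondence $f$ of degree $-1$ such that
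\[e,\qquad\mathsf h=\sum_k(k-n)\Fp_k,\qquad f\]
form an $\mathfrak{sl}_2$-triple, with $e$ and $f$ nilpotent.

Letting it act on each factor, we get three commuting triples $(e_j,\mathsf h_j,f_j)$ on $\Chow_*(X_B^3)$. Then
\[(e_1-e_2,\ \mathsf h_1+\mathsf h_2,\ f_1-f_2)\]
is again an $\mathfrak{sl}_2$-triple. The first two projections agree on the small diagonal, so $(e_1-e_2)\mu=0$. Every nonzero eigencomponent of $\mu$ for $\mathsf h_1+\mathsf h_2$ is therefore a highest weight vector of a finite-dimensional representation. So its weight is nonnegative. This means that $\mu_{abc}=0$ unless $a+b\ge2n$.

In the same way, $\mu_{abc}=0$ unless $a+c\ge2n$ and $b+c\ge2n$. Adding the three inequalities gives $a+b+c\ge3n$. Hence $\mu^{(s)}=0$ for $s>n$. With Lemma~\ref{lem: defect}, we get $\mu^{(s)}=0$ for all $s\ne0$.\qed

\section{Applications to OG10 type}\label{sec: OG10}
Theorem~\ref{thm: main} covers the LSV fibration of a general cubic fourfold and all its \'etale twists. We now show that every projective Lagrangian fibration of OG10 type is a specialization of these.

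\subsection{Very general fibrations}
Let $\pi\colon X\to\BP^5$ be a Lagrangian fibration of a projective hyper-K\"ahler variety of OG10 type. Let $\eta_X\in H^2(X,\BZ)$ be the primitive class on the ray of $\pi^*\CO(1)$. It is isotropic.

The discriminant form of $H^2(X,\BZ)$ is anisotropic, on a group of order three. So $\eta_X$ has divisibility one, and
\[H^2(X,\BZ)\cong\mathsf U\oplus\eta_X^\perp/\eta_X,\]
where $\mathsf U$ is a hyperbolic plane containing $\eta_X$. The lattice $\eta_X^\perp/\eta_X$ is $\mathsf U^2\oplus E_8(-1)^2\oplus A_2(-1)$. Up to sign, this is the primitive cohomology lattice of a cubic fourfold.

The next lemma is a consequence of known Torelli theorems; compare the introduction of \cite{DMS24}.

\begin{lem}\label{lem: general}
Suppose that $X$ has Picard number two, and that the Hodge structure on $\eta_X^\perp/\eta_X$ is very general. Then $\pi$ is isomorphic to an \'etale Shafarevich--Tate twist of the LSV fibration of a very general cubic fourfold.
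\end{lem}
\begin{proof}
The period map of cubic fourfolds is dominant \cite{Laz10}. So $\eta_X^\perp/\eta_X$ is the primitive Hodge structure of a very general cubic. Let $Y$ be its LSV fibration. By \cite[Theorem~D]{DMS24} and \cite{Sac23}, the lattice $H^2(Y,\BZ)$ is the orthogonal sum of this Hodge structure and a hyperbolic plane containing $\eta_Y$.

Hence there is an isometry $\varphi\colon H^2(X,\BZ)\to H^2(Y,\BZ)$ which takes $\eta_X$ to $\eta_Y$ and induces a Hodge isometry on the quotients $\eta^\perp/\eta$. It takes the period of $X$ to $[\sigma_Y+c\,\eta_Y]$ for some $c\in\BC$.

By \cite{AR21}, this is the period of an analytic Shafarevich--Tate twist $Y^c$ of $Y$. The twist is K\"ahler \cite{Aba24}. It carries an integral $(1,1)$-class of positive square, so it is projective by Huybrechts' criterion. The twisting class is then torsion \cite{AR21}, and so $Y^c$ is an \'etale twist; see \cite[Section~6.4]{Yu26}.

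The Hodge isometry $\varphi\colon H^2(X,\BZ)\to H^2(Y^c,\BZ)$ matches two nonzero nef classes, so it respects the positive cones. The monodromy group in OG10 type is the full group of orientation-preserving isometries \cite{Ono22}. Thus $\varphi$ is a parallel transport operator.

Both ample cones are two-dimensional, and $\varphi$ matches their isotropic boundary rays $\eta_X$ and $\eta_Y$. So $\varphi$ takes ample classes near $\eta_X$ to ample classes. By the global Torelli theorem \cite[Theorem~1.3]{Mar11}, it is induced by an isomorphism $X\cong Y^c$. This isomorphism identifies the fibrations, since it matches $\eta_X$ and $\eta_Y$.
\end{proof}

\subsection{Specialization}

\begin{thm}\label{thm: OG10}
Every Lagrangian fibration $\pi\colon X\to\BP^5$ of a projective hyper-K\"ahler variety of OG10 type has a multiplicative Lefschetz decomposition.
\end{thm}
\begin{proof}
Let $H$ be an ample line bundle on $X$, and put $\eta=\pi^*\CO(1)$. By \cite{Mat16}, the fibration extends to all small deformations of $X$ to which $\eta$ extends. In a locally complete algebraic family of deformations of $(X,H,\eta)$, the period of $\eta^\perp/\eta$ fills an open subset of its period domain. So Lemma~\ref{lem: general} applies to a very general member.

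Restrict the family to a curve through $X$ and a very general member. We obtain a nonsingular pointed curve $(C,0)$, a smooth projective family $\mathcal X\to C$, and a morphism $\mathcal X\to\BP^5\times C$ whose fiber at $0$ is $\pi$. By Theorem~\ref{thm: main}, a very general fiber has a multiplicative Lefschetz decomposition. As its Picard number is two, $\theta=aH+b\eta$ with $a,b\in\BQ$ and $a>0$.

The family is defined over a countable field. So a very general fiber, with its map to $\BP^5$, is identified with the geometric generic fiber by an isomorphism of their ground fields. We obtain on the latter the projectors and the inverses of the Lefschetz isomorphisms. These finitely many cycles, and the rational equivalences required in Definition~\ref{def: MLD}, are defined over a finite extension of $\BC(C)$.

Now specialize them at a place over $0$. Specialization commutes with proper pushforward and refined Gysin maps \cite[Section~20.3]{Ful98}. Since $\mathcal X\to C$ is smooth, it therefore commutes with composition of correspondences over $\BP^5$, and with their action on triple fiber products. All the identities of Definition~\ref{def: MLD} persist on $X$. The class $aH+b\eta$ is $\pi$-ample there, which completes the proof.
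\end{proof}

Theorem~\ref{thm A} follows from Theorem~\ref{thm: OG10} and Lemma~\ref{lem: realization}.

\begin{proof}[Proof of Corollary~\ref{cor D}]
Relative correspondences restrict to open subsets of the base, and the small diagonal induces the intersection product on the Chow groups of $\pi^{-1}(U)$. This gives (1). Under the realization of \cite{CH00}, the small diagonal induces the cup-product of $R\pi_*\BQ$; see \cite[Section~2.2]{MSY25}. So (2) follows from properties (1) and (2) of Theorem~\ref{thm A}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aba24} A.~Abasheva, \emph{Shafarevich--Tate groups of holomorphic Lagrangian fibrations II}, preprint, 2024.

\bibitem{AR21} A.~Abasheva and V.~Rogov, \emph{Shafarevich--Tate groups of holomorphic Lagrangian fibrations}, preprint, 2021.

\bibitem{Ari13} D.~Arinkin, \emph{Autoduality of compactified Jacobians for curves with plane singularities}, J. Algebraic Geom. 22 (2013), 363--388.

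\bibitem{Ayo10} J.~Ayoub, \emph{Note sur les op\'erations de Grothendieck et la r\'ealisation de Betti}, J. Inst. Math. Jussieu 9 (2010), 225--263.

\bibitem{BFIM26} Y.~Bae, J.~Feusi, A.~Iribar L\'opez, and S.~Molcho, \emph{Weight decomposition for toroidal abelian fibrations}, arXiv:2608.14337.

\bibitem{BMSY24} Y.~Bae, D.~Maulik, J.~Shen, and Q.~Yin, \emph{On generalized Beauville decompositions}, arXiv:2402.08861.

\bibitem{Bea86} A.~Beauville, \emph{Sur l'anneau de Chow d'une vari\'et\'e ab\'elienne}, Math. Ann. 273 (1986), 647--651.

\bibitem{CH00} A.~Corti and M.~Hanamura, \emph{Motivic decomposition and intersection Chow groups I}, Duke Math. J. 103 (2000), 459--522.

\bibitem{DM91} C.~Deninger and J.~Murre, \emph{Motivic decomposition of abelian schemes and the Fourier transform}, J. Reine Angew. Math. 422 (1991), 201--219.

\bibitem{DMS24} Y.~Dutta, D.~Mattei, and E.~Shinder, \emph{Twists of intermediate Jacobian fibrations}, arXiv:2411.01953.

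\bibitem{Eis95} D.~Eisenbud, \emph{Commutative algebra with a view toward algebraic geometry}, Springer, 1995.

\bibitem{FGvS99} B.~Fantechi, L.~G\"ottsche, and D.~van Straten, \emph{Euler number of the compactified Jacobian and multiplicity of rational curves}, J. Algebraic Geom. 8 (1999), 115--133.

\bibitem{Ful98} W.~Fulton, \emph{Intersection theory}, second ed., Springer, 1998.

\bibitem{GK85} G.-M.~Greuel and H.~Kn\"orrer, \emph{Einfache Kurvensingularit\"aten und torsionsfreie Moduln}, Math. Ann. 270 (1985), 417--425.

\bibitem{Jin16} F.~Jin, \emph{Borel--Moore motivic homology and weight structure on mixed motives}, Math. Z. 283 (2016), 1149--1183.

\bibitem{Kle05} S.~Kleiman, \emph{The Picard scheme}, in Fundamental algebraic geometry, Amer. Math. Soc., 2005, 235--321.

\bibitem{Kun93} K.~K\"unnemann, \emph{A Lefschetz decomposition for Chow motives of abelian schemes}, Invent. Math. 113 (1993), 85--102.

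\bibitem{Laz10} R.~Laza, \emph{The moduli space of cubic fourfolds via the period map}, Ann. of Math. 172 (2010), 673--711.

\bibitem{LSV17} R.~Laza, G.~Sacc\`a, and C.~Voisin, \emph{A hyper-K\"ahler compactification of the intermediate Jacobian fibration associated with a cubic 4-fold}, Acta Math. 218 (2017), 55--135.

\bibitem{Mar11} E.~Markman, \emph{A survey of Torelli and monodromy results for holomorphic-symplectic varieties}, in Complex and differential geometry, Springer, 2011, 257--322.

\bibitem{Mat16} D.~Matsushita, \emph{On deformations of Lagrangian fibrations}, in K3 surfaces and their moduli, Birkh\"auser, 2016, 237--243.

\bibitem{MSY25} D.~Maulik, J.~Shen, and Q.~Yin, \emph{Perverse filtrations and Fourier transforms}, Acta Math. 234 (2025), 1--69.

\bibitem{MSY26} D.~Maulik, J.~Shen, and Q.~Yin, \emph{Multiplicative decomposition theorem via deformation quantizations}, arXiv:2612.10076.

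\bibitem{Ono22} C.~Onorati, \emph{On the monodromy group of desingularised moduli spaces of sheaves on K3 surfaces}, J. Algebraic Geom. 31 (2022), 425--465.

\bibitem{Sac23} G.~Sacc\`a, \emph{Birational geometry of the intermediate Jacobian fibration of a cubic fourfold}, with an appendix by C.~Voisin, Geom. Topol. 27 (2023), 1479--1538.

\bibitem{Wil15} J.~Wildeshaus, \emph{On the interior motive of certain Shimura varieties: the case of Picard surfaces}, Manuscripta Math. 148 (2015), 351--377.

\bibitem{Yu26} H.~Yu, \emph{Autoduality of compactified Pryms for \'etale double covers of curves with planar singularities}, arXiv:2605.29432.

\end{thebibliography}
\end{document}
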